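# Beating One Half in Online Assortment Optimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** In online assortment optimization with adversarial customers, the greedy policy earns half the revenue of a clairvoyant policy. Better guarantees have required assumptions on the inventories or on the choice model. We give a polynomial-time 0.505-competitive algorithm for arbitrary inventories, rewards and substitutable choice models. We also show that $1-1/e$ is unattainable: no algorithm beats the Gompertz constant $G=0.5963\ldots$. This constant is the exact optimal ratio as individual choice probabilities tend to zero. Against the standard LP benchmark, the exact optimal ratio is $1/2$.

## 1. The problem and the results

We study the model of Golrezaei, Nazerzadeh and Rusmevichientong [GNR]. A seller has $c_j\ge1$ units of each product $j$ and earns $r_j\ge0$ per unit sold. An adversary fixes customers $t=1,\dots,T$ in advance. The seller knows neither the sequence nor $T$.

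On arrival, customer $t$ reveals a downward-closed family $\mathcal S_t$ of assortments and a choice function $\phi_t$. The seller offers a set $S\in\mathcal S_t$ of in-stock products. The customer buys at most one product, choosing $j\in S$ with probability $\phi_t(S,j)$. We set $\phi_t(S,j)=0$ for $j\notin S$ and assume only *weak substitutability*:
$$\phi_t(S,j)\ge\phi_t(S',j)\qquad\text{for } j\in S\subseteq S'\in\mathcal S_t .$$

We use three quantities.

- ALG is the algorithm's expected revenue.
- OPT is the best expected revenue of a clairvoyant policy, which knows the customers in advance but not their choices.
- LP, which is at least OPT, is the value of the choice-based linear program. It enforces inventories only in expectation.

Competitive ratios refer to OPT unless stated otherwise.

### Previous results

**General choice models.** Greedy is $1/2$-competitive [CF], even against LP [GNR]. Inventory balancing approaches $1-1/e$ as the smallest inventory grows, but gives $1/2$ at unit inventory [GNR, MS]. To our knowledge, $1/2$ has remained the best guarantee for arbitrary inventories. Deterministic algorithms cannot beat it.

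**Assortments of size one.** This special case is online matching with stochastic rewards [MP]. For vanishing probabilities, Goyal and Udwani [GU] obtain 0.596, and Huang et al. [HJ+] obtain 0.611 with equal rewards. For arbitrary probabilities, Udwani [U] recently broke the $1/2$ barrier, obtaining 0.531, or 0.591 with equal rewards.

**Upper bounds.** The best bound we know against OPT is $1-1/e$ [KVV], which also holds for vanishing probabilities [AS]. Against LP it is 0.594; see [U, §1.3].

### New results

Let
$$G=\int_0^\infty \frac{e^{-u}}{1+u}\,du=0.59634\ldots$$

**Theorem 1.** There is a randomized online algorithm with $\mathrm{ALG}\ge0.505\,\mathrm{OPT}$ on every instance. It uses a number of arithmetic operations and static assortment-optimization calls that is polynomial in $T$ and $\sum_jc_j$.

**Theorem 2.** There is a deterministic online algorithm with $\mathrm{ALG}\ge(G-\frac32\sqrt p)\,\mathrm{OPT}$ whenever $\phi_t(S,j)\le p$ for all $t,S,j$. A customer's total purchase probability may still be 1.

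**Theorem 3.** Fix $p\in(0,1]$. Even with unit rewards, unit inventories and all $\phi_t(S,j)\le p$, no randomized online algorithm has ratio

- (a) above $G$ against OPT, or
- (b) above $1/2$ against LP.

| Optimal ratio | Previously | This paper |
|---|---|---|
| Against OPT | $[1/2,\ 1-1/e]$ | $[0.505,\ G]$ |
| Against OPT, as $p\to0$ | $[1/2,\ 1-1/e]$ | exactly $G$ |
| Against LP | $[1/2,\ 0.594]$ | exactly $1/2$ |

### Approach

We start from the framework that Feng, Niazadeh and Saberi [FNS] use for Bayesian arrivals. One follows a fractional plan, discards unavailable products, and uses *sub-assortment sampling* so that each remaining product sells with exactly its planned probability.

We have no prior, so we build the plan online. We mix it with an adaptive greedy choice, in the spirit of the semi-adaptive matching algorithm of [MWZ]. By Theorem 3(b), comparison with the LP cannot show any gain. Instead, we couple the algorithm with the clairvoyant policy. The coupling produces independent fair coins that tend to show heads when the clairvoyant offers items that we still have.

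## 2. From assortments to sale vectors

**Lemma 1 (sub-assortment sampling [FNS, Proposition 3]; found independently in [GIU]).** Let $S\in\mathcal S_t$ and $0\le y\le\phi_t(S,\cdot)$. One can sample in polynomial time a random $\tilde S\subseteq S$ with $\mathbb E\,\phi_t(\tilde S,\cdot)=y$.

Call each unit of inventory an *item*. There are $N=\sum_jc_j$ items, and item $i$ has the reward $r_i$ of its product. For $x\in\mathbb R_+^N$, let $\hat x_j$ be the sum of $x_i$ over the items of product $j$. Define
$$P_t=\bigl\{x\in\mathbb R_+^N:\ \hat x\le Y\text{ for some }Y\in\operatorname{conv}\{\phi_t(S,\cdot):S\in\mathcal S_t\}\bigr\}.$$
This polytope is down-closed, and its points have coordinate sum at most 1. Maximizing a nonnegative linear function over $P_t$ takes one static assortment call, in which each product gets the largest coefficient among its items.

Any $x\in P_t$ supported on unsold items can be implemented exactly. Write $\hat x\le Y=\sum_S\pi_S\phi_t(S,\cdot)$ and proceed as follows.

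1. Draw $S\sim\pi$ and discard the products with $\hat x_j=0$.
2. Apply Lemma 1 to the remaining set with targets $\phi_t(S,j)\hat x_j/Y_j$. Substitutability makes these targets admissible.
3. If product $j$ is bought, hand over its item $i$ with probability $x_i/\hat x_j$.

Item $i$ then sells with probability exactly $x_i$.

It therefore suffices to study *runs*. A run is a random sequence $J_1,\dots,J_T$, where $J_t$ is the item sold at time $t$, or $0$ for no sale. Write
$$X_{ti}=\Pr[J_t=i\mid J_1,\dots,J_{t-1}],$$
and let $A_{ti}$ indicate that $i$ is unsold before time $t$. We require $X_{ti}=0$ when $A_{ti}=0$. A bar denotes the value at time $T+1$, so $\bar A_i$ indicates that $i$ is never sold.

By backward induction, the optimal clairvoyant policy can be taken to be deterministic. If it sells each product's items in a fixed order, it defines a run $J^*$ with $X_t^*\in P_t$. Let
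$$z_i=\sum_t\mathbb EX_{ti},\qquad o_i=\sum_t\mathbb EX^*_{ti}$$
be the probabilities that the algorithm and the benchmark sell $i$. Then $\mathrm{ALG}=\sum_i r_iz_i$ and $\mathrm{OPT}=\sum_i r_io_i$.

We write $\langle a,b\rangle=\sum_i r_ia_ib_i$ and $a\cdot b=\sum_i a_ib_i$. All other vector operations are coordinatewise.

## 3. Three probabilistic lemmas

Exponential thresholds were introduced for single offers with vanishing probabilities in [MP], and were shared with the benchmark in [GU]. The following version is exact for every run.

**Lemma 2 (thresholds).** Let $\tau_1,\dots,\tau_T$ and $R_1,\dots,R_N$ be independent $\mathrm{Exp}(1)$ variables, independent of a given run. Then the *thresholds*
$$\theta_i=\sum_tX_{ti}\tau_t+\bar A_iR_i$$
are independent $\mathrm{Exp}(1)$ variables.

*Proof.* Fix $s\in\mathbb R_+^N$ and put $s_0=0$. Let $\mathcal H_t$ be generated by $(J_u,\tau_u)_{u\le t}$, and define
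$$Z_t=\exp\Bigl(-\sum_{u\le t}\tau_u\,s\cdot X_u\Bigr)\prod_{i:\,A_{t+1,i}=1}\frac1{1+s_i}.$$
Then
$$Z_t=Z_{t-1}\,e^{-\tau_t\,s\cdot X_t}\,(1+s_{J_t}).\tag{1}$$
Given $\mathcal H_{t-1}$, the last two factors are independent, with means $(1+s\cdot X_t)^{-1}$ and $1+s\cdot X_t$. So $Z$ is a martingale. Integrating out $R$ gives $Z_T=\mathbb E[e^{-s\cdot\theta}\mid\mathcal H_T]$, and hence
$$\mathbb E[e^{-s\cdot\theta}\mid\mathcal H_t]=Z_t.\tag{2}$$
At $t=0$, this says that $\theta$ has Laplace transform $\prod_i(1+s_i)^{-1}$. ∎

For the algorithm's run, define
$$Q_{ti}=\prod_{u<t}\frac1{1+X_{ui}}.$$

**Lemma 3 (coupling).** The algorithm's run and the benchmark's run can be coupled with i.i.d. fair bits $\psi_1,\dots,\psi_T$ so that the following holds. For every item $i$, and every $[0,1]$-valued function $W$ of the algorithm's run that vanishes when $\bar A_i=0$,
$$\mathbb E\Bigl[W\sum_t\psi_tX^*_{ti}\Bigr]\ \ge\ \mathbb E\Bigl[W\Bigl(1-\frac{\bar Q_i}2\Bigr)\Bigr]-\frac{1-o_i}2 .$$

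*Proof.* **Construction.** Take the bits independent of the benchmark's run. Split every item $i$ into two copies $(i,0)$ and $(i,1)$. When $J_t^*=i$, regard only the copy $(i,\psi_t)$ as sold. This is a run on $2N$ items, in which each copy of $i$ has sale probability $X^*_{ti}/2$.

Apply Lemma 2 to this run, with auxiliary variables $\tau_t^*$ and $R_{(i,b)}$. Its proof is unchanged if $\mathcal H_t$ also contains $\psi_1,\dots,\psi_t$. Let $\theta$ and $\theta'$ be the thresholds of the 0-copies and the 1-copies. These are $2N$ independent $\mathrm{Exp}(1)$ variables.

The algorithm's threshold vector has the same law as $\theta$, and we identify the two. That is, we draw $\theta$ first, and then draw the algorithm's variables and the benchmark's variables independently from their conditional laws given $\theta$.

**An identity.** We claim that for every bounded measurable $h$,
$$\mathbb E[h(\theta)\psi_tX^*_{ti}]=\mathbb E[h(\theta)\psi_t\mathbf 1\{J_t^*=i\}].\tag{3}$$
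By uniqueness of Laplace transforms, it suffices to take $h(\theta)=e^{-s\cdot\theta}$. Extend $s$ by zero to the 1-copies. By (2), we may replace $h(\theta)$ on both sides by the martingale $Z_t$ of the doubled run. When $\psi_t=1$, no 0-copy is sold at time $t$, so (1) gives
$$\psi_tZ_t=\psi_tZ_{t-1}e^{-\tau_t^*\,s\cdot X_t^*/2}.$$
Given $\mathcal H_{t-1}$, the right side is independent of $J_t^*$. This proves (3).

**The bound.** By conditional independence, (3) also holds with $W$ in place of $h(\theta)$. Summing over $t$ gives
$$\mathbb E\Bigl[W\sum_t\psi_tX^*_{ti}\Bigr]=\mathbb E\bigl[W\,\mathbf 1\{(i,1)\text{ is sold}\}\bigr].$$
The two copies of $i$ share the term $\sum_tX^*_{ti}\tau_t^*/2$ in their thresholds. So, almost surely, $\theta_i'<\theta_i$ holds in exactly two cases:

- $(i,1)$ is sold;
- neither copy is sold and $R_{(i,1)}<R_{(i,0)}$.

The second case has probability $(1-o_i)/2$. Since $W\le1$ and $\theta'$ is independent of $(\theta,W)$,
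$$\mathbb E\bigl[W\,\mathbf 1\{(i,1)\text{ is sold}\}\bigr]\ge\mathbb E[W(1-e^{-\theta_i})]-\frac{1-o_i}2.$$
Finally, condition on the algorithm's run. If $\bar A_i=1$, then $\theta_i=\sum_tX_{ti}\tau_t+R_i$, so $e^{-\theta_i}$ has conditional mean $\bar Q_i/2$. ∎

The coins may also be correlated with the algorithm's inventory in harmful ways. The next lemma bounds this harm with no assumption on the dependence. Its proof uses a supermartingale of Azéma–Yor type [AY].

**Lemma 4 (monotone weights).** Let $\xi_1,\dots,\xi_T$ be i.i.d. fair signs and let $u_1,\dots,u_T$ be constants. Let $1=w_1\ge\dots\ge w_{T+1}\ge0$ be random variables that depend on the signs arbitrarily. Then
$$\mathbb E\sum_{t=1}^Tw_t\Bigl(u_t\xi_t-\frac{u_t^2}2\Bigr)\le1-\mathbb Ew_{T+1}.$$

*Proof.* Put $M_t=\sum_{k\le t}(u_k\xi_k-u_k^2/2)$ and $H_t=\max_{0\le k\le t}M_k$. By summation by parts, the sum in the lemma equals
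$$\sum_{t=1}^T(w_t-w_{t+1})M_t+w_{T+1}M_T.$$
This is at most
$$(1-w_{T+1})H_T+w_{T+1}M_T\ \le\ 1-w_{T+1}+\max(H_T-1,\,M_T).$$
Let $\Phi_t=H_t-1+e^{M_t-H_t}$, so $\Phi_0=0$. The inequalities $e^v\ge0$ and $e^v\ge1+v$ give
$$\max(H_T-1,M_T)\le\Phi_T,\qquad \Phi_t\le H_{t-1}-1+e^{M_t-H_{t-1}}.$$
Since $\mathbb E e^{u\xi-u^2/2}=e^{-u^2/2}\cosh u\le1$, the process $\Phi$ is a supermartingale for the filtration of the signs. Hence $\mathbb E\Phi_T\le0$. ∎

## 4. Proof of Theorem 1

### 4.1 The algorithm

For $q\in[0,1]$, define
$$V(q)=1.0385-0.031q,\qquad D(q)=1.1065-0.099q,\qquad f(q)=\frac{V(q)}{D(q)}.$$
The function $f$ is positive, increasing and convex, with $f(1)=1$. Also $f(q)\ge q$, because $qD(q)\le D(1)=V(1)\le V(q)$.

Give item $i$ the weight
$$w_{ti}=A_{ti}f(Q_{ti}).$$
It starts at 1 and never increases. For customer $t$, the algorithm takes three steps, breaking ties by a fixed rule.

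1. **Greedy vector.** Choose $g_t\in P_t$ maximizing $\langle g_t,w_t\rangle$.

2. **Plan.** Choose $x_t\in P_t$ maximizing the concave function
$$x\ \longmapsto\ \mathbb E\bigl\langle (1-0.2g_t)\,x-0.4x^2,\ w_t\bigr\rangle .\tag{4}$$
The expectation is over the algorithm's own run on the first $t-1$ customers. Thus $x_t$ depends on customers $1,\dots,t$, but not on the realized purchases.

3. **Offer.** Use sub-assortment sampling to implement
$$X_t=A_t\,(0.8x_t+0.2g_t).$$

The vector $X_t$ lies in $P_t$ because $P_t$ is convex and down-closed. We first assume that (4) is maximized exactly.

### 4.2 What the plan guarantees

The $i$th partial derivative of (4) at $x_t$ is $r_i\,\mathbb E[w_{ti}(1-X_{ti})]$. Moreover,
$$\mathbb E[w_{ti}(1-X_{ti})]\ge\mathbb Ew_{t+1,i}\ge\mathbb E\bar w_i .$$
Apply first-order optimality against the point $\mathbb EX_t^*\in P_t$, and sum over $t$:
$$\sum_t\mathbb E\langle x_t(1-X_t),w_t\rangle\ \ge\ \sum_ir_io_i\,\mathbb E\bar w_i\ \ge\ \sum_ir_i\bigl(\mathbb E\bar w_i-(1-o_i)\bigr).\tag{5}$$

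### 4.3 What the greedy vector guarantees

Use the coupling of Lemma 3. Both $X_t^*$ and $x_t$ belong to $P_t$, and $w_t\ge\bar w$. So on every outcome,
$$\langle g_t,w_t\rangle\ge\psi_t\langle X_t^*,\bar w\rangle+(1-\psi_t)\langle x_t,w_t\rangle.$$
Sum over $t$ and take expectations. Lemma 3, with $W=\bar w_i$, bounds the first term.

For the second term, write $1-\psi_t=(1-\xi_t)/2$, where the $\xi_t$ are i.i.d. fair signs. The plans are deterministic, so Lemma 4 applies with $u_t=\kappa x_{ti}$ for any $\kappa>0$. It gives
$$\sum_tx_{ti}\,\mathbb E[\xi_tw_{ti}]\le\frac{1-\mathbb E\bar w_i}{\kappa}+\frac\kappa2\sum_tx_{ti}^2\,\mathbb Ew_{ti}.$$
Together, these bounds yield
$$\sum_t\mathbb E\Bigl\langle g_t-\frac{x_t}2+\frac{\kappa x_t^2}4,\ w_t\Bigr\rangle\ \ge\ \sum_ir_i\left(\mathbb E\Bigl[\bar w_i\Bigl(1-\frac{\bar Q_i}2\Bigr)\Bigr]-\frac{1-\mathbb E\bar w_i}{2\kappa}-\frac{1-o_i}2\right).\tag{6}$$

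### 4.4 Combining the guarantees

Take $\kappa=13.2$, and add $0.901$ times (5) to $0.198$ times (6). We have $0.901+0.198/2=1$ and $0.198/(2\kappa)=0.0075$. The right side is therefore
$$\sum_ir_i\bigl(\mathbb E[\bar w_iD(\bar Q_i)]-1.0075+o_i\bigr)=\mathrm{OPT}-\sum_ir_i\bigl(V(1)-\mathbb E[\bar A_iV(\bar Q_i)]\bigr).$$
The left side is $\sum_{t,i}r_i\,\mathbb E[w_{ti}B(x_{ti},g_{ti})]$, where
$$B(x,g)=0.802x+0.198g-0.0674x^2-0.1802xg.$$

Define
$$\Delta(q,X)=V(q)-(1-X)\,V\Bigl(\frac q{1+X}\Bigr).$$
Given the algorithm's past, the expected decrease of $A_{ti}V(Q_{ti})$ at time $t$ is $A_{ti}\Delta(Q_{ti},X_{ti})$. Telescoping gives
$$\mathrm{OPT}\le\sum_{t,i}r_i\,\mathbb E\Bigl[A_{ti}\bigl(f(Q_{ti})B(x_{ti},g_{ti})+\Delta(Q_{ti},X_{ti})\bigr)\Bigr].\tag{7}$$

**Claim.** For $q,x,g\in[0,1]$ and $X=0.8x+0.2g$,
$$f(q)B(x,g)+\Delta(q,X)\le1.9794\,X.$$

*Proof.* Since $g^2\le g$,
$$1.0025X-\frac{X^2}{16}=0.802x+0.2005g-0.04x^2-0.02xg-0.0025g^2\ \ge\ B(x,g).$$
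Since $1/(1+X)\ge1-X$,
$$\Delta(q,X)=X\Bigl(1.0385-\frac{0.062q}{1+X}\Bigr)\le X(1.0385-0.062q)+0.062qX^2.$$
The combined coefficient of $X^2$ is $0.062q-f(q)/16$, which is nonpositive because $f(q)\ge q$. So the expression in the claim is at most
$$X\bigl(1.0025f(q)+1.0385-0.062q\bigr).$$
The bracket is convex in $q$. It equals $1.97939\ldots$ at $q=0$ and $1.979$ at $q=1$. ∎

Substituting the claim into (7) gives $\mathrm{OPT}\le1.9794\,\mathrm{ALG}$, and $1/1.9794>0.5052$.

### 4.5 Polynomial running time

Only the plan needs to be approximated. Put $\delta_t=10^{-5}/t^2$ and $h_t=\max_{y\in P_t}\langle y,\mathbf1\rangle$. Serving customer $t$ alone shows that $h_t\le\mathrm{OPT}$.

**Estimation.** Estimate $\mathbb Ew_{ti}$ and $\mathbb E[w_{ti}(1-0.2g_{ti})]$ from $\lceil N/\delta_t^2\rceil$ fresh simulations that use the plans already computed. Each estimate has variance at most $\delta_t^2/(4N)$. So in each of the two families, the largest error has expectation at most $\delta_t/2$.

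**Optimization.** Maximize the empirical version $F$ of (4) by the Frank–Wolfe method, starting at $x=0$. The gradient is nonnegative on $P_t$, so one assortment call finds $y\in P_t$ maximizing the *gap* $\nabla F(x)\cdot(y-x)$. While the gap exceeds $\delta_th_t$, replace $x$ by $x+\frac{\delta_t}2(y-x)$.

Since $\sum_i r_i(y_i-x_i)^2\le2h_t$, each step increases $F$ by at least $\delta_t^2h_t/4$. Since $F\le h_t$, there are at most $4/\delta_t^2$ steps. The method also supplies the convex combination needed in Section 2.

**Error.** At the resulting plan, the gap of the true function (4) has expectation at most $3\delta_th_t$. The simulations are independent of the real purchases, so conditional on the simulations the plans are deterministic. The proof above then applies, except that (5) loses the sum of the true gaps. This sum has expectation at most $5\cdot10^{-5}\,\mathrm{OPT}$. Finally,
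$$\frac{1-5\cdot10^{-5}}{1.9794}>0.505 .$$
This proves Theorem 1. ∎

## 5. Proof of Theorem 2

We use the discount function that Goyal and Udwani [GU] found for single offers. For $L\ge0$, let
$$f_0(L)=\int_0^\infty\frac{e^{-u}}{1+L+u}\,du,\qquad V_0(L)=(1+L)f_0(L)=1-\int_0^\infty\frac{ue^{-u}}{1+L+u}\,du.$$
Then $f_0(0)=V_0(0)=G$. Integration by parts gives $f_0'=f_0-1/(1+L)$, and hence $V_0'=f_0+V_0-1$. Differentiating under the integrals gives
$$-(1-G)\le f_0'\le0,\qquad 0\le V_0'\le\tfrac14,\qquad V_0''\ge-\tfrac12.$$

**Algorithm.** Put $L_{ti}=\sum_{u<t}X_{ui}$ and $w_{ti}=A_{ti}f_0(L_{ti})$. Choose $X_t\in P_t$, supported on unsold items, to maximize $\langle X_t,w_t\rangle$. A single assortment attains this maximum, with each product represented by its item of largest weight. So the algorithm is deterministic. Sold items have weight zero, so $X_t$ is also a maximizer over all of $P_t$.

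**The algorithm's side.** For $X\in[0,p]$, Taylor's theorem gives
$$(1-X)V_0(L+X)\ge V_0(L)+X(f_0(L)-1)-\frac{X^2}2.$$
Hence
$$Xf_0(L)+V_0(L)-(1-X)V_0(L+X)\le(1+p/2)X.$$
Telescoping as in Section 4.4, we obtain
$$\sum_t\mathbb E[X_{ti}w_{ti}]+G-\mathbb E[\bar A_iV_0(\bar L_i)]\le(1+p/2)z_i.\tag{8}$$

**The benchmark's side.** Apply Lemma 2 to both runs, this time without doubling, and identify their threshold vectors. Then
$$\sum_tX^*_{ti}=\theta_i-\bar A_i^*R_i^*-E_i,\qquad\text{where } E_i=\sum_tX^*_{ti}(\tau_t^*-1).$$
Multiply by $\bar w_i\in[0,G]$ and take expectations, one term at a time.

- Given the algorithm's run, an unsold item has mean threshold $1+\bar L_i$. So $\mathbb E[\bar w_i\theta_i]=\mathbb E[\bar A_iV_0(\bar L_i)]$.
- We have $\mathbb E[\bar w_i\bar A_i^*R_i^*]\le G(1-o_i)$.
- The variable $E_i$ has mean zero and variance at most $po_i$. Also $0\le G-\bar w_i\le G(1-\bar A_i)+(1-G)\bar L_i$, and this upper bound has mean $z_i$. Hence $\mathbb E(G-\bar w_i)^2\le z_i$. By Cauchy–Schwarz, $\mathbb E[\bar w_iE_i]=\mathbb E[(\bar w_i-G)E_i]\le\sqrt{po_iz_i}$.

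The greedy choice ensures $\langle X_t,w_t\rangle\ge\langle X_t^*,\bar w\rangle$. Therefore
$$\sum_t\mathbb E\langle X_t,w_t\rangle\ge\sum_ir_i\Bigl(\mathbb E[\bar A_iV_0(\bar L_i)]-G+Go_i-\sqrt{po_iz_i}\Bigr).$$
Combining this with (8) gives
$$G\cdot\mathrm{OPT}\le\Bigl(1+\frac p2\Bigr)\mathrm{ALG}+\frac{\sqrt p}2(\mathrm{OPT}+\mathrm{ALG}).$$
Since $\mathrm{ALG}\le\mathrm{OPT}$ and we may assume $p\le1$, Theorem 2 follows. ∎

## 6. Proof of Theorem 3

The instance has the triangular structure of [KVV]. We repartition the products in every phase, so that the algorithm cannot keep its unsold products together.

### The instance

Take $n=a^2$ for a large integer $a$, and let $M\ge m_0=\lceil1/p\rceil$. There are $nM$ products, each with unit reward and unit inventory. Phases are numbered $k=n,n-1,\dots,1$. Phase $k$ begins with a set $U_k$ of $kM$ products, where $U_n$ contains all products.

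1. Partition $U_k$ uniformly at random into $k$ blocks of size $M$.
2. Customers with parameters $m=M,M-1,\dots,m_0$ arrive. If $S$ lies within one block and $|S|\le m$, the customer buys each $j\in S$ with probability $1/m$. From any other assortment, the customer buys nothing.
3. Retire a uniformly random block. The other blocks form $U_{k-1}$.

These choice functions are weakly substitutable and bounded by $p$. The random instance does not depend on the algorithm. So it suffices to bound the algorithm's average revenue.

A clairvoyant policy offers the unsold part of the block that is about to be retired. This part has size exactly $m$ when the customer with parameter $m$ arrives, so every customer buys. Thus $\mathrm{OPT}=n(M-m_0+1)$.

### Part (a)

Fix an online algorithm. Let $y_n=1$, and let $y_{k-1}$ be the expected unsold fraction of $U_k$ at the end of phase $k$. The retired block is uniform. So $y_{k-1}$ is also the expected unsold fraction of that block, and of $U_{k-1}$ when $k\ge2$. Retired products never sell afterwards. Hence the algorithm's average revenue is
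$$nM\Bigl(1-\frac1n\sum_{k=0}^{n-1}y_k\Bigr).\tag{9}$$

Let $\rho$ be the largest unsold fraction of a block at the start of phase $k$. Given the earlier phases, each block's unsold fraction has mean equal to that of $U_k$ and variance at most $1/(4M)$. Therefore
$$\mathbb E\rho\le y_k+\delta,\qquad \delta=\sqrt{n/(4M)}.$$
The customer with parameter $m$ buys with probability at most $\min(1,M\rho/m)$. Given $\rho$, the expected number of sales in the phase is thus at most $M\eta(\rho)$, where
$$\eta(q)=\int_0^1\min(1,q/v)\,dv.$$
The function $\eta$ is continuous, nondecreasing and concave, and $\eta(q)=q(1-\ln q)$ on $(0,1]$. Jensen's inequality gives
$$y_{k-1}\ge y_k-\frac{\eta(y_k+\delta)}k.$$
Fix $n$ and let $M\to\infty$ along a subsequence on which all $y_k$ converge. The limits, still denoted $y_k$, satisfy
$$y_{k-1}\ge y_k-\frac{\eta(y_k)}k.\tag{10}$$

Put $u_k=(n-a)/(k-a)$. We show by downward induction that $y_k\ge e^{1-u_k}$ for $2a\le k\le n$. The case $k=n$ is immediate. For $k>2a$ we have $1\le u_k\le a-1$, and the map $y\mapsto y-\eta(y)/k$ is increasing on $[e^{-k},1]$. So (10) gives
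$$y_{k-1}\ge e^{1-u_k}\Bigl(1-\frac{u_k}k\Bigr)\ge\exp\Bigl(1-u_k-\frac{u_k}{k-u_k}\Bigr)\ge\exp\Bigl(1-u_k-\frac{u_k}{k-a-1}\Bigr)=e^{1-u_{k-1}}.$$

By (9), the competitive ratio is at most $1-\frac1n\sum_{k=2a}^{n-1}e^{1-u_k}$. As $a\to\infty$, this tends to
$$1-\int_0^1e^{1-1/x}\,dx=1-\int_0^\infty\frac{e^{-u}}{(1+u)^2}\,du=G.$$

### Part (b)

Modify step 2 so that each phase has $M$ customers, all with parameter $m=M$. Offering the whole retiring block to every customer sells each product once in expectation. So $\mathrm{LP}=nM$.

Given $\rho$, the algorithm now makes at most $M\rho$ expected sales in a phase. So (10) becomes $y_{k-1}\ge(1-1/k)y_k$, which gives $y_k\ge k/n$. By (9), the ratio against LP is at most $\frac12+\frac1{2n}$. Letting $n\to\infty$ completes the proof. ∎

## 7. What remains open

We have not determined the optimal ratio for arbitrary choice probabilities. It lies between $0.505$ and $G$. For assortments of size one, the constant in [U] remains better than ours. Our hard instances satisfy weak substitutability but are not random-utility models, so narrower classes such as multinomial logit may admit ratios above $G$.
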